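\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{thmintro}{Theorem}
\newtheorem*{conjintro}{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem*{defintro}{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Bun}{Bun}   \DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\Eis}{Eis}   \DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\QCoh}{QCoh} \DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Rep}{Rep}   \DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom} \DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gr}{Gr}     \DeclareMathOperator{\Hck}{Hck}
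\DeclareMathOperator{\gr}{gr}     \DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}   \DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Spec}{Spec} \DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ad}{ad}     \DeclareMathOperator*{\colim}{colim}
\newcommand{\pr}{\mathrm{pr}}     \newcommand{\id}{\mathrm{id}}
\newcommand{\spec}{\mathrm{spec}} \newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\cO}{\mathcal{O}}     \newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}     \newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}     \newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}     \newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}     \newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}     \newcommand{\cR}{\mathcal{R}}
\newcommand{\sfp}{\mathsf{p}}     \newcommand{\sfq}{\mathsf{q}}
\newcommand{\sfs}{\mathsf{s}}     \newcommand{\bc}{\mathbf{c}}
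\newcommand{\bo}{\mathbf{o}}      \newcommand{\IC}{\mathrm{IC}}
\newcommand{\LL}[1]{{}^{L}{#1}}   \newcommand{\BdR}{B_{\mathrm{dR}}}

\title[Whittaker coefficients of Eisenstein series]{Whittaker coefficients of
Eisenstein series and the categorical Langlands correspondence for classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove, for every quasi-split reductive $p$-adic group and every parabolic
subgroup, that the enhanced Whittaker coefficient on $\Bun_G$ carries geometric
Eisenstein series to spectral Eisenstein series. This is the categorical form of
the compatibility of the local Langlands correspondence with parabolic induction,
and it is the working hypothesis of the programme of Hansen and Mann. Together with
their results and those of Helm--Solleveld--Xu and Bertoloni Meli--Koshikawa, it
gives the categorical conjecture of Fargues and Scholze, with
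$\overline{\mathbb Q}_\ell$-coefficients, for the very well-understood classical
groups. The proof rests on an analogue of Euler's identity for homogeneous
functions, which we obtain from the second Chern class of the universal bundle.

\medskip\noindent\textsc{R\'esum\'e.}
Pour tout groupe r\'eductif $p$-adique quasi-d\'eploy\'e, le coefficient de
Whittaker enrichi transforme les s\'eries d'Eisenstein g\'eom\'etriques en s\'eries
d'Eisenstein spectrales. La conjecture cat\'egorique de Fargues et Scholze en
r\'esulte pour les groupes classiques auxquels s'applique la strat\'egie de Hansen
et Mann.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a $p$-adic field and $G$ a quasi-split connected reductive group over
$F$. By Bernstein's theory, the smooth representations of $G(F)$ are built by
parabolic induction from supercuspidal representations of Levi subgroups. Vogan
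\cite{Vog} and Haines \cite{Hai} asked how the local Langlands correspondence
interacts with this structure. Moussaoui \cite{Mou} sharpened the question by
defining cuspidality and cuspidal supports for enhanced parameters, and he answered
it for split classical groups. His definitions were extended to all groups in
\cite{AMS}.

Following Fargues and Scholze \cite{FS}, the correspondence is now expected to come
from an equivalence
\[
D(\Bun_G)\simeq\IndCoh(\Par_G).
\]
Here $\Bun_G$ is the stack of $G$-bundles on the Fargues--Fontaine curve, $\Par_G$
is the stack of Langlands parameters, and the coefficients are
$\Lambda=\overline{\mathbb Q}_\ell$ with $\ell\neq p$. Representations of $G(F)$ are
the sheaves on the open stratum of trivial bundles. Both sides have a parabolic
induction. A parabolic subgroup $P$ with Levi factor $M$ gives the geometric
Eisenstein series $\Eis_P\colon D(\Bun_M)\to D(\Bun_G)$. It also gives maps
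\[
\Par_M\xleftarrow{\ \sfq\ }\Par_P\xrightarrow{\ \sfp\ }\Par_G,
\]
and hence the spectral Eisenstein series $\Eis_P^{\spec}=\sfp_*\sfq^*$.

The purpose of this article is to compare these two inductions. One can do so
without knowing the correspondence, because the spectral action $*$ of
$\QCoh(\Par_G)$ on $D(\Bun_G)$ provides a candidate for it.

\begin{defintro}
Fix a Whittaker datum $(U,\psi)$. For $C\in D(\Bun_G)$, let $\Wh_G(C)$ be the complex
of $(U(F),\psi)$-coinvariants of the stalk of $C$ at the trivial bundle. The
\emph{enhanced Whittaker coefficient} $\bc_G(C)\in\QCoh(\Par_G)$ is determined by
\[
R\Gamma(\Par_G,\cV\otimes\bc_G(C))=\Wh_G(\cV*C)
\]
for perfect complexes $\cV$ with quasi-compact support.
\end{defintro}

\begin{conjintro}[Hansen--Mann, {\cite[Conjecture 5.4.1]{HM}}; see also \cite{Han}]
There is an isomorphism of functors
$\bc_G\circ\Eis_P\simeq\Eis_P^{\spec}\circ\,\bc_M$.
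\end{conjintro}

Our main result is the following (Theorem \ref{main}).

\begin{thmintro}
The conjecture holds for every quasi-split group $G$, every parabolic subgroup $P$
and every prime $p$.
\end{thmintro}

Hansen and Mann made this conjecture the working hypothesis of their programme for
proving the categorical correspondence. For classical groups their programme has two
further inputs. One is the generic categorical correspondence of Helm, Solleveld and
Xu \cite{HSX}. The other is a count of cuspidal objects. It follows from the
classification of cuspidal coherent sheaves by Bertoloni Meli and Koshikawa
\cite{BMK}, and from the description of supercuspidal representations by cuspidal
enhanced parameters that goes back to M\oe glin and Moussaoui. We thus obtain the
next statement (Theorem \ref{cllc}).

\begin{thmintro}
Let $G$ be a quasi-split unitary, symplectic, special orthogonal or general spin
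group which is very well-understood in the sense of \cite[\S8]{HM}. Then the
categorical conjecture of Fargues and Scholze holds for $G$ with coefficients in
$\overline{\mathbb Q}_\ell$.
\end{thmintro}

The remaining hypothesis bears on the classical correspondence for $G$, above all on
its agreement with the Fargues--Scholze parametrization. According to \cite{HM} it
holds for a large class of classical groups, and we add nothing to that list. The
main theorem also has consequences for arbitrary groups. For example, if $G$ is split
then $\bc_G$ sends the representation compactly induced from an Iwahori subgroup to
the coherent Springer sheaf (Corollary \ref{springer}).

The proof has two parts. In the first we make the whole of $\Par_P$ act (Theorem
\ref{enhanced}).

\begin{thmintro}
To each $\cF\in\QCoh(\Par_P)$ one can attach functorially a functor
$\Eis_{\cF}\colon D(\Bun_M)\to D(\Bun_G)$, in such a way that $\Eis_{\cO}=\Eis_P$ and
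\[
\Eis_{\sfq^*\cM\otimes\cF\otimes\sfp^*\cV}(A)\simeq\cV*\Eis_{\cF}(\cM*A).
\]
\end{thmintro}

This produces a map between the two sides of the conjecture. In the second part we
show that the map is invertible. Both sides are graded by an integer $d$, the degree
of a line bundle attached to the $M$-bundle. For $d<0$ both vanish, and for $d=0$ the
assertion is Rodier's heredity theorem. Now $d$ is the integral of a Chern class.
We move this class across the Hecke operators, from the Eisenstein series to the
Whittaker functional, where it acts by a scalar. This expresses multiplication by $d$
through a morphism of complexes on $\Par_P$ which vanishes to leading order
(Proposition \ref{euler}). Hence $d$ kills the cone of the comparison map in the
first degree where that cone could be nonzero.

Let us indicate the origin of the ideas. For a projective curve, the analogue of the
main theorem is proved in \cite{GLC}, after \cite{BG,Ras}, using factorization
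categories and Zastava spaces. We use neither. On the Fargues--Fontaine curve,
Eisenstein series are studied in \cite{Ham,HI,HHS}. Their commutation with Hecke
operators up to a filtration is proved in \cite{Ham} for a Borel subgroup and
announced in \cite{HHS} in general. In \cite{HM}, Hansen and Mann state that they
expect to prove their conjecture jointly with Hamann. Our first part adapts the
Drinfeld--Pl\"ucker formalism of \cite{AB,Gai}. The action of characteristic classes
on the Satake category comes from \cite{Gin,BF}, and the idea of integrating such
operators over a curve appears in \cite{Ber,LW}. The computation in the appendix is
a case of the geometric Casselman--Shalika formula \cite{FGV}, and the reduction to
quasi-minuscule representations is borrowed from Ng\^o and Polo \cite{NP}.

The article is organized as follows.

Section 2 fixes conventions and recalls what we use about Hecke operators, the
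spectral action, Eisenstein series and Whittaker coefficients.

In Section 3 we construct the functors $\Eis_{\cF}$.

In Section 4 we define the characteristic class of a modification. We compute it on
Eisenstein series, across a Hecke operator, and on Whittaker coefficients.

Section 5 contains the proof of the main theorem, and Section 6 its consequences.

The appendix proves the vanishing statement needed in Section 4.

\section{Preliminaries}

\subsection{Sheaves and the mirror curve}\label{sheaves}

We fix a square root in $\Lambda$ of the cardinality $q$ of the residue field. All
v-stacks are over $\overline{\mathbb F}_q$. All functors are derived, and derived
categories are regarded as $\infty$-categories. As in \cite{HHS}, $D(-)$ is the
sheaf theory with coefficients in $\Lambda$ obtained from the motivic formalism of
\cite{Sch}; on $\Bun_G$ it agrees with the category $D_{\mathrm{lis}}$ of \cite{FS}.
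We use the six operations, excision, and the fact that a sheaf with vanishing
geometric stalks is zero.

Let $X=\mathrm{Div}^1$ be the space of degree one divisors on the curve. It is proper
and cohomologically smooth of dimension one. Its local systems are the continuous
representations of the Weil group $W_F$, with the same cohomology. We write
$\Lambda(1)$ for the cyclotomic character, so that
\begin{equation}\label{cohX}
R\Gamma(X,\Lambda(1))\simeq\Lambda[-1]\oplus\Lambda[-2].
\end{equation}
For $\pr\colon Y\times X\to Y$, the functor $\pr^*$ has the left adjoint
$\pr_\sharp=\pr_*(-\otimes\omega_X)$. Let $I$ be a finite set and let $Y$ be a point
or $\Bun_G$. By Drinfeld's lemma, the $W_F^I$-equivariant objects of $D(Y)$ form a
full subcategory of $D(Y\times X^I)$ \cite[IV.7, IX.1]{FS}. We call its objects
\emph{lisse}. On them, $\pr_\sharp$ is group homology.

Let $\cE$ be a vector bundle on the curve over a base $S$. Its restriction to a
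variable degree one divisor is a vector bundle on an untilt, and so has Chern classes
$c_i(\cE)\in H^{2i}(S\times X,\Lambda(i))$. If $S$ is a geometric point, $S\times X$
has the same \'etale site as the curve, whose Picard group is $\mathbb Z$. The Kummer
sequence then shows that
\[
\bo:=c_1(\cO(1))\in H^2(X,\Lambda(1))
\]
is nonzero, and $c_1(\cE)=\deg(\cE)\,\bo$ for every $\cE$.

Take $S=X$ and $\cE=\cO(x)$, which is trivialized off the diagonal
$\Delta\subset X\times X$. Its class with supports is a map
$\tau\colon\Delta_*\Lambda\to\Lambda(1)[2]$, the twist coming from the second factor.
The class $\tau$ lifts $\bo$ on each fibre, so it trivializes the invertible sheaf
$\Delta^!\Lambda(1)[2]$. We use it to identify $\omega_X$ with $\Lambda(1)[2]$, and
then $\bo$ has trace $1$. If $s$ is a section of $\pr\colon Y\times X\to Y$ and
$\cT\in D(Y\times X)$, the Gysin map
\begin{equation}\label{gysin}
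s^*\cT=\pr_*(s_*s^*\cT)\xrightarrow{\ \tau\ }\pr_\sharp\cT
\end{equation}
is the pullback by $s$ of the unit $\cT\to\pr^*\pr_\sharp\cT$. Indeed $\tau$ is the
map of kernels defining that unit.

\subsection{Hecke operators}

We write $\LL G=\widehat G\rtimes\Gamma$, where $\Gamma$ is the Galois group of a
finite splitting field, and $\Rep$ for finite-dimensional representations. Over $X^I$
we have the loop groups $L^+G\subset LG$ and the Grassmannian $\Gr_G=LG/L^+G$. We
denote by $\xi$ a local equation for the sum of the legs $x_i$.

The stack $\Hck_G^I$ classifies modifications $\cE_1\dashrightarrow\cE_2$ at the legs,
and $h_j$ is its projection to $(\cE_j,(x_i))$. The position of $\cE_2$ relative to
$\cE_1$ maps $\Hck_G^I$ to $L^+G\backslash\Gr_G$.

\begin{theo}[Fargues--Scholze, {\cite[Chapter VI]{FS}}, \cite{Sch}]\label{satake}
There are functors $V\mapsto S_V$ from $\Rep(\LL G^I)$ to $D(L^+G\backslash\Gr_G)$,
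monoidal for convolution and compatible with maps $I\to J$. The sheaf $S_V$ is
universally locally acyclic over $X^I$. The complex $\RHom(S_V,S_{V'})$ lies in
nonnegative degrees and its $H^0$ is $\Hom(V,V')$. A morphism $S_V\to S_{V'}$ is
determined by its restriction to the locus of distinct legs.
\end{theo}

The Hecke operator is the endofunctor $T_V=h_{2!}(h_1^*(-)\otimes S_V)$ of
$D(\Bun_G\times X^I)$. It preserves lisse objects \cite[IX.2]{FS}. Our sign
convention is that for $G=\mathbb G_m$ the weight $\nu$ replaces $\cE$ by
$\cE(-\nu x)$. The opposite convention differs from ours by the Chevalley
involution. Adopting it would replace $\widehat P$ by the opposite parabolic in all
statements.

\subsection{Stacks of parameters and the spectral action}\label{par}

Fix an open subgroup of the wild inertia which is normal in $W_F$ and has trivial
image in $\Gamma$. Let $W$ be a discretization of the quotient of $W_F$ by this
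subgroup \cite[VIII.1]{FS}. For $H=G,M,P$, consider the derived stack
$Z^1(W,\widehat H)/\widehat H$ of maps $BW\to B\LL H$ over $B\Gamma$. It is open and
closed in the stack of all parameters, and these substacks exhaust it
\cite{FS,Zhu}. The corresponding direct factor of $D(\Bun_G)$ consists of the objects
$C$ such that the chosen subgroup acts trivially on every $T_VC$ \cite[IX.5]{FS}. All
our functors respect these factors (for $\Eis_P$ see Remark \ref{filtration}). We
therefore fix $W$ and keep the notations $\Par_H$, $D(\Bun_G)$, $D(\Bun_M)$ for the
factors. On lisse objects of this level, the homology of $W_F$ is that of $W$.

A representation $V$ of $\LL H$ gives a $W$-equivariant vector bundle on $\Par_H$,
still denoted by $V$. We write $\int V$ for its $W$-homology. Thus
$\int\cO=\cO\oplus\cO[1]$.

Let $\Fin_{/BW}$ be the category of finite sets $I$ with a map $x\colon I\to BW$. It
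is sifted, and the colimit of the sets $I$ is $BW$. Let $R$ be a commutative algebra
with an action of $\LL H$. The stack of maps $BW\to\Spec(R)/\LL H$ over $B\Gamma$ is
then affine over $\Par_H$, with algebra
\begin{equation}\label{chiral}
\textstyle\int^{\otimes}R=\displaystyle\colim_{(I,x)\in\Fin_{/BW}}\ \bigotimes_{i\in I}R_{x_i}.
\end{equation}
This is the colimit of $R$ over $BW$ in commutative algebras. In particular
$\int^\otimes$ preserves pushouts, and $\int^\otimes\Sym V=\Sym\int V$.

\begin{theo}[Fargues--Scholze, {\cite[X.1]{FS}}]\label{spectral}
For reductive $G$, the symmetric monoidal category $\QCoh(\Par_G)$ is the colimit over
$\Fin_{/BW}$ of the categories $\QCoh(B\widehat G^I)$. It is generated by the bundles
$V$. The operators $T_V$, with their $W^I$-actions, define an action of it on
$D(\Bun_G)$.
\end{theo}

\subsection{Eisenstein series}\label{eis}

Let $P=MN$ be a parabolic subgroup, which we may assume proper. With
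$\Bun_M\xleftarrow{q_P}\Bun_P\xrightarrow{p_P}\Bun_G$, one sets
\[
\Eis_P(A)=p_{P!}(q_P^*A\otimes\IC).
\]
Here $\IC$ is the square root of the dualizing complex of $q_P$ given by
$\delta_P^{1/2}$ \cite{HI}, \cite[\S2.1]{HHS}. The fibres of $q_P$ are connected.

Choose an $F$-rational cocharacter $\lambda$ of the centre of $M$ which lies in the
coroot lattice of $G$ and is positive on the roots of $N$. Summing over all absolute
roots of $G$, put
\[
\varpi=\sum_\alpha\langle\alpha,\lambda\rangle\,\alpha .
\]
For each root $\beta$, the number $\langle\varpi,\beta^\vee\rangle$ is a positive
multiple of $\langle\beta,\lambda\rangle$. So $\varpi$ is a character of $M$ and,
dually, a central cocharacter of $\LL M$ which is positive on $\widehat N$.

\begin{defi}
The \emph{height} of an $M$-bundle $\cE$ is $-\deg\varpi(\cE)$. The height of the
component of $\Gr_M$ containing $\nu(\xi)$ is $\langle\varpi,\nu\rangle$; with several
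legs one adds the contributions. Representations of $\LL M^I$ and sheaves on
$\Par_M$ are graded by the action of $\varpi$, and this grading is also called the
height.
\end{defi}

If $\cM\in\QCoh(\Par_M)$ has height $j$ and $A\in D(\Bun_M)$ has height $d$, then
$\cM*A$ has height $d+j$. Indeed this holds for Hecke operators.

\begin{lemm}\label{weights}
The algebra $\sfq_*\cO$ has heights $\leq0$, and its part of height $0$ is $\cO$.
\end{lemm}

\begin{proof}
As a pointed space, $BW$ is a sifted colimit of finite wedges of circles. So the ring
of functions on $Z^1(W,\widehat P)$ is a colimit of rings $\cO(\widehat P^r)$. These
have heights $\leq 0$, with part of height $0$ equal to $\cO(\widehat M^r)$. Finally
$\sfq_*\cO$ is the cohomology of $\widehat{\mathfrak n}=\operatorname{Lie}\widehat N$
with coefficients in this ring, and $\widehat{\mathfrak n}^*$ has negative heights.
\end{proof}

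\subsection{Whittaker coefficients}\label{whit}

We have $\Bun_U=B\underline{U(F)}$. Up to the choice of a Haar measure, $\Wh_G$ is
pullback to $\Bun_U$, followed by tensor product with $\psi^{-1}$ and by $R\Gamma_c$.
The same formula defines $\Wh_G\colon D(\Bun_G\times X^I)\to D(X^I)$. The functor
$\bc_G$ of the introduction commutes with colimits.

Choose $(U,\psi)$ in its conjugacy class so that $PU$ is open in $G$. Then $U\cap P$
maps isomorphically onto a maximal unipotent subgroup of $M$. With the restriction of
$\psi$, it gives the Whittaker datum that we use for $M$.

\begin{rema}\label{adjoint}
In \cite{Han,HM} the enhanced coefficient $c_\psi$ is the right adjoint of
$\cV\mapsto\cV*\cInd_{U(F)}^{G(F)}\psi$. For $\pi$ in finitely many Bernstein blocks,
$\Hom(\cInd_{U(F)}^{G(F)}\psi,\pi)$ is naturally the space of
$(U(F),\psi)$-coinvariants of $\pi$ \cite[Appendix A]{Han}. So $c_\psi$ and $\bc_G$
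agree on compact objects. They agree everywhere if only finitely many blocks lie over
each component of $\Par_G$. This is the case for the groups of Theorem \ref{cllc},
whose Fargues--Scholze parameters come from the classical correspondence.
\end{rema}

\begin{lemm}\label{rodier}
If $A\in D(\Bun_M)$ has negative height, then $\Wh_G\Eis_P(A)=0$. There is a natural
map $r\colon\Wh_M(A)\to\Wh_G\Eis_P(A)$, which is invertible when $A$ has height $0$.
\end{lemm}

\begin{proof}
Embed $G/P$ in the projective space of a representation whose highest weight is a
multiple of $\varpi$. A reduction to $P$ of the trivial bundle gives a line subbundle
of a trivial vector bundle. Its degree is $\leq0$, so the reduction has height
$\geq0$. If the height is $0$, the subbundle comes from a line defined over $F$. Hence
the reductions of height $0$ are parametrized by $\underline{G(F)/P(F)}$.

It follows that for $A$ of height $0$ the stalk of $\Eis_P(A)$ at the trivial bundle
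is parabolically induced from that of $A$. Rodier's theorem \cite{Rod,CS} identifies
its $(U(F),\psi)$-coinvariants with $\Wh_M(A)$. In general $\Wh_M(A)$ only depends on
the summand of height $0$ of $A$, and $r$ is induced by the inclusion of that summand.
\end{proof}

\section{Spectral action on Eisenstein series}

In this section we construct the functors $\Eis_{\cF}$. We first place the functors
$T_V\Eis_PT_\rho$ in a category of local kernels. We then show that the maps between
them which we need have no higher homotopies. This reduces all questions of coherence
to identities between representations.

\subsection{A category of kernels}

Fix a finite set $I$. Let $\cK_I^\circ$ be the category of sheaves with bounded support
on $L^+P\backslash\Gr_G$. The stack $\Bun_P\times_{\Bun_G,h_1}\Hck_G^I$ maps to
$L^+P\backslash\Gr_G$, so each $K\in\cK_I^\circ$ defines a functor
\[
\Eis^K\colon D(\Bun_M\times X^I)\to D(\Bun_G\times X^I),\qquad
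\Eis^K(A)=h_{2!}\bigl(h_1^*(q_P^*A\otimes\IC)\otimes K\bigr).
\]
The constant sheaf $\delta$ on the unit section gives $\Eis_P$, and
$\Eis^{K\star S_V}=T_V\circ\Eis^K$.

Let $\cD$ be the invertible sheaf on $L^+M\backslash\Gr_M$ whose value at a
modification of types $(\nu_i)$ is $\boxtimes_i\Lambda(d_i/2)[d_i]$, where
$d_i=\langle2\rho_N,\nu_i\rangle$ and $2\rho_N$ is the sum of the roots of $N$. It is
multiplicative for convolution. With
$\Gr_G\xleftarrow{\iota}\Gr_P\xrightarrow{\pi}\Gr_M$, define
\[
\gr\colon\cK_I^\circ\to D(L^+M\backslash\Gr_M),\qquad\gr K=\pi_!\iota^*K\otimes\cD .
\]
Here we use that a pro-unipotent group acting trivially does not change the category
of equivariant sheaves \cite[VI.4]{FS}. The Satake equivalence is compatible with
constant terms \cite[VI.7, VI.9, IX.7]{FS}: naturally in $I$,
\begin{equation}\label{ct}
\gr S_V\simeq S_{V|\LL M^I}.
\end{equation}

Next we let $M$ act. Let $LM^+\subset LM$ be the closed submonoid of those $m$ with
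$mL^+Nm^{-1}\subset L^+N$. Then $LP^+=L^+N\cdot LM^+$ is a closed submonoid of $LP$
containing $L^+P$. Put $\Gr_P^+=LP^+/L^+P$. Since $L^+N\backslash LP^+=LM^+$, we have
\begin{equation}\label{positive}
L^+P\backslash LP^+/L^+P=(L^+M\backslash LM^+/L^+M)\times_{BL^+M}BL^+P .
\end{equation}
In other words, a modification $\cE_1\dashrightarrow\cE_2$ of $P$-bundles of type
$LP^+$ is determined by $\cE_2$ and by the induced modification of $M$-bundles. By
\eqref{positive}, every sheaf on $L^+P\backslash\Gr_P^+$ is a pullback by $\pi$, and
this pullback is fully faithful.

Let $\Rep^+(\LL M^I)$ be the monoidal subcategory of representations whose weights
$(\nu_i)$ satisfy $\langle\alpha,\nu_i\rangle\geq0$ for all roots $\alpha$ of $N$. For
$\rho$ in it, let $J_\rho$ be the sheaf $\pi^*(S_\rho\otimes\cD)$ on $\Gr_P^+$. By
\eqref{positive} the functor $\rho\mapsto J_\rho$ is monoidal. So $\Rep^+(\LL M^I)$ acts
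on $\cK_I^\circ$ by $!$-convolution on the left. We have
\begin{equation}\label{linear}
\gr(J_\rho\star K)\simeq S_\rho\star\gr K,\qquad
\Eis^{J_\rho\star K}\simeq\Eis^K\circ\,T_\rho .
\end{equation}

The first formula holds because $\iota$ and $\pi$ are $LP$-equivariant and
$\gr J_\rho=S_\rho$. For the latter, note that the fibres of $\pi$ on $\Gr_P^+$ are the
iterated affine bundles $L^+N/mL^+Nm^{-1}$, whose cohomology with compact supports is
$\cD^{-2}$.

The second formula is base change along \eqref{positive}, together with the isomorphism
$h_2^*\IC\simeq h_1^*\IC\otimes\cD$. The square of this isomorphism compares two
computations of the dualizing complex of the stack of such modifications. Taking the
square root amounts to local class field theory for the unramified character
$\delta_P^{1/2}$.

The formulas \eqref{linear} come from base change. They are therefore coherently
compatible with convolution and with maps $I\to J$, just as for Hecke operators. We use
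the usual sign rule in the commutativity constraints; the shift in $\cD$ accounts for
the difference between the rules for $M$ and for $G$.

Let $L$ be the character $\lambda$ of $\widehat M$, extended trivially to $\Gamma$, and
put $J=J_{L^{\boxtimes I}}$. Inverting $L^{\boxtimes I}$ in $\Rep^+(\LL M^I)$ gives
$\Rep(\LL M^I)$. Hence, by \cite[\S2]{Rob}, the category
\[
\cK_I=\colim\bigl(\cK_I^\circ\xrightarrow{J\star}\cK_I^\circ\xrightarrow{J\star}\cdots\bigr)
\]
is a module over $\Rep(\LL M^I)$, naturally in $I$.

From now on put $H=M\times G$. Then $\Rep(\LL H^I)$ acts on $\cK_I$, and we write
$\sigma K$ for the action. By \eqref{linear}, the functors $\gr$ and $K\mapsto\Eis^K$
extend to $\cK_I$. The first is linear over $\Rep(\LL M^I)$ and the second over
$\Rep(\LL H^I)$.

\begin{prop}\label{kernels}
Let $K\in\cK_I$.
\begin{enumerate}
\item If $\gr K=0$, then $K=0$.
\item If $\gr K$ is supported in heights $\geq0$, then
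$\RHom(K,\delta)\to\RHom(\gr K,\gr\delta)$ is an isomorphism.
\end{enumerate}
\end{prop}

\begin{proof}
Write $K=J^{-k}K_k$ with $K_k\in\cK_I^\circ$ and $K_{k+1}=J\star K_k$, for
$k\geq k_0$. The geometric points of the support of $K_{k_0}$ have the form $nm$, with
$n\in LN$ and $m\in LM$ of bounded pole order. For $j$ large, all the products
$\lambda(\xi)^jnm$ lie in $LP^+$. Now $J^j$ is supported on $L^+N\lambda(\xi)^j$. So for
$k$ large $\iota^*K_k$ is supported on $\Gr_P^+$, and it is the pullback of
$\gr K_k\otimes\cD$. As $\iota$ is surjective on geometric points, (1) follows.

The pieces of $\Gr_P$ of given height stratify $\Gr_G$, and the union of the strata of
height less than a given integer is closed \cite[VI.3]{FS}. The sheaf $J^k\star\delta$
lives on a single stratum, say of height $a$. In case (2), for $k$ large, $K_k$ is
extended by zero from the open union of the strata of height $\geq a$. The stratum of
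height $a$ is closed in this union. So $\RHom(K_k,J^k\star\delta)$ can be computed on
that stratum. There both sheaves are pullbacks to the closed subspace $\Gr_P^+$, and
the complex equals $\RHom(\gr K_k,\gr(J^k\star\delta))$. Pass to the colimit over $k$.
\end{proof}

\begin{rema}\label{filtration}
The same argument shows that $S_V$ has a finite filtration in $\cK_I$ with graded pieces
$V_j\delta$, where $V_j$ is the part of $V$ of height $j$. So $T_V\Eis_P(A)$ is filtered
by the $\Eis_P(T_{V_j}A)$. Since wild inertia is a pro-$p$ group, $\Eis_P$ respects the
direct factors of \S\ref{par}.
\end{rema}

\subsection{Pl\"ucker relations}

We embed $\LL P$ in $\LL H$ by projection and inclusion. A representation $\sigma$ of
$\LL H^I$ thus restricts to $\LL P^I$ and to $\LL M^I$, and in particular it has
heights. By \eqref{ct} and \eqref{linear}, $\gr(\sigma\delta)=S_{\sigma|\LL M^I}$. So a
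morphism $\varphi\colon\sigma\delta\to\delta$ gives an $\LL M^I$-invariant linear form
$\gr\varphi$ on $\sigma$. This construction is compatible with maps $I\to J$.

\begin{lemm}\label{plucker}
Let $\sigma,\sigma'\in\Rep(\LL H^I)$.
\begin{enumerate}
\item For $\varphi\colon\sigma\delta\to\delta$, we have
$\gr(\sigma'\varphi)=\id_{\sigma'}\otimes\gr\varphi$.
\item If all heights of $\sigma$ are $\geq0$, the space of maps $\sigma\delta\to\delta$ is
discrete, and $\gr$ identifies it with $\Hom_{\LL P^I}(\sigma,\Lambda)$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) Let $\sigma'$ act at a second copy of the legs. The identity is then the restriction,
along $I\sqcup I\to I$, of an identity between morphisms of Satake sheaves over
$X^{I\sqcup I}$. By Theorem \ref{satake} we may check the latter where the legs are
distinct. There the Grassmannians are products and the convolutions are exterior
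products, so the identity is the K\"unneth formula.

(2) Apply Proposition \ref{kernels}(2) and Theorem \ref{satake} for $M$. They show that
the space is discrete and equal to $\Hom_{\LL M^I}(\sigma,\Lambda)$. Such a form factors
through the quotient of $\sigma$ of height $0$. The group $\widehat N^I$ acts trivially on
this quotient, since $\widehat{\mathfrak n}$ raises heights.
\end{proof}

Let $R$ be the ring of functions on $\LL H/\LL P=\widehat G/\widehat N$. It is finitely
generated, and $\widehat G/\widehat N$ is open in $\Spec R$. Choose a finite-dimensional
subrepresentation $\kappa\subset R$ whose zero locus is the complement. Let
$\mathrm{Kos}=R\otimes\bigwedge^\bullet\kappa$ be its Koszul complex.

\begin{prop}\label{module}
The object $\delta\in\Ind(\cK_I)$ is a module over $R^{\boxtimes I}$, coherently in $I$.
When $I$ has one element, $\mathrm{Kos}\otimes_R\delta=0$.
\end{prop}

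\begin{proof}
Let $\mathcal C_I$ be the ordinary monoidal category of algebraic representations of
$\LL H^I$, of any dimension, all of whose heights are $\geq0$. For every $\sigma$ we have
\[
\Hom_{\LL H^I}(\sigma,R^{\boxtimes I})=\Hom_{\LL P^I}(\sigma,\Lambda).
\]
The $\widehat N^I$-coinvariants of an irreducible $\sigma$ are its part of lowest height.
So this space can be nonzero only when the lowest height is $0$. Hence
$R^{\boxtimes I}\in\mathcal C_I$.

By Lemma \ref{plucker}(2), $R^{\boxtimes I}$ represents the functor
$\sigma\mapsto\mathrm{Map}(\sigma\delta,\delta)$ on $\mathcal C_I$. That is, it is the
endomorphism object of $\delta$ for the action of $\mathcal C_I$. By \cite[\S4.7.1]{Lur}
it has a canonical algebra structure, and $\delta$ is a module over it. These structures
are natural for the monoidal functors $\mathcal C_I\to\mathcal C_J$.

It remains to identify the multiplication and the transition maps. They are morphisms in
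ordinary categories, so no homotopies are involved. By Lemma \ref{plucker}(1), the
multiplication corresponds to the tensor product of invariant forms, so it is the usual
one. The transition maps correspond to restriction of invariant forms from $\LL P^I$ to
$\LL P^J$, so they are given by the product and the unit of $R$.

The object $\mathrm{Kos}\otimes_R\delta$ has a finite filtration with graded pieces
$(\bigwedge^j\kappa)\delta[j]$. By Lemma \ref{plucker}(1), $\gr$ sends the connecting maps
to the Koszul differentials of the form $\kappa\to\Lambda$ given by evaluation at the base
point. This form is nonzero, so we get an exact complex of representations of $\LL M$.
There are no negative extensions between Satake sheaves, whence
$\gr(\mathrm{Kos}\otimes_R\delta)=0$. Now apply Proposition \ref{kernels}(1).
\end{proof}

For $\sigma,\sigma'\in\Rep(\LL H^I)$, an $\LL P^I$-linear map $\sigma\to\sigma'$ is the same
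thing as a map between the corresponding free $R^{\boxtimes I}$-modules. It therefore
induces a map of kernels $\sigma\delta\to\sigma'\delta$.

\subsection{The enhanced Eisenstein functor}

Let $\mathcal F\!\mathit{un}$ be the category of $\Lambda$-linear functors
$D(\Bun_M)\to D(\Bun_G)$ commuting with colimits. By Theorem \ref{spectral} it is a module
over $\QCoh(\Par_H)$.

\begin{theo}\label{enhanced}
There is a $\QCoh(\Par_H)$-linear functor
\[
\QCoh(\Par_P)\to\mathcal F\!\mathit{un},\qquad\cF\mapsto\Eis_{\cF},
\]
which commutes with colimits and satisfies $\Eis_{\cO}=\Eis_P$. For
$\sigma\in\Rep(\LL H^I)$, the $W^I$-equivariant functor $\Eis_\sigma$ is the one underlying
$\Eis^{\sigma\delta}$. This identification is natural in $I$ and for $\LL P^I$-linear maps.
\end{theo}

\begin{proof}
For $A\in D(\Bun_M)$ the objects $\Eis^{\sigma\delta}(A)$ are lisse. So Proposition
\ref{module} makes $\Eis_P$ a module over $\bigotimes_{i\in I}R_{x_i}$, coherently in
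$(I,x)\in\Fin_{/BW}$. A sifted colimit of commutative algebras is also their colimit as
associative algebras. Hence $\Eis_P$ is a module over the algebra $\cR=\int^\otimes R$ of
\eqref{chiral}. We obtain a linear functor $\cF\mapsto\cF\otimes_{\cR}\Eis_P$ on
$\cR$-modules, that is, on sheaves on the stack of maps $BW\to\Spec(R)/\LL H$.

Since $BW$ is connected, $\Par_P$ is the open substack where the base point maps into
$B\LL P$. The sheaves which vanish on this open substack are generated under colimits by
the objects $\cM\otimes(\mathrm{Kos}\otimes_R\cR)$ with $\cM\in\QCoh(\Par_H)$. Here $R$ maps
to $\cR$ through the base point. Our functor kills these objects by Proposition
\ref{module}, so it factors through $\QCoh(\Par_P)$. The last assertions hold by
construction.
\end{proof}

\section{The characteristic class of a modification}

In this section we define a class $c$ of degree two on the Hecke stack. It plays the role
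of the Chern class of the determinant line bundle. Unless otherwise stated there is a single
leg, denoted by $y$.

\subsection{Definition and value on Eisenstein series}

Work on $\Hck_G\times X$, and let $\Delta$ be the locus where the last coordinate is $y$.
Represent the universal class $\ch_2$ by a morphism $\Lambda\to\Lambda(2)[4]$ on the
classifying stack. Pull it back using the adjoint bundles $\ad\cE_1$ and $\ad\cE_2$. The
modification identifies the two pullbacks off $\Delta$. So their difference is canonically a
class with supports in $\Delta$.

\begin{defi}
The class $c\in H^2(\Hck_G,\Lambda(1))$ is defined by the following equality in
$H^4_\Delta(\Hck_G\times X,\Lambda(2))$:
\[
\ch_2(\ad\cE_2)-\ch_2(\ad\cE_1)=c\cdot\tau .
\]
Cup product with $c$ gives a transformation $c_V\colon T_V\to T_V(1)[2]$, natural in $V$.
\end{defi}

The class $c$ is additive under composition of modifications at the same leg. It does not
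change if $\cE_1$ and $\cE_2$ are simultaneously modified away from $y$, because cohomology
with supports can be computed in any neighbourhood of $\Delta$.

Consider the modifications of $P$-bundles of type $L^+P\lambda(\xi)L^+P$. By
\eqref{positive}, $(\cE_2,y)$ identifies their moduli stack with $\Bun_P\times X$. Let $\eta$
be a generator of $H^1(X,\Lambda(1))$.

\begin{prop}\label{ceis}
There is a constant $b\in\Lambda$ with the following property. Over the locus where $\cE_2$
has height $d$, the pullback of $c$ to $\Bun_P\times X$ is
\[
(d+b)\,\bo+\zeta\otimes\eta
\]
for some $\zeta\in H^1(\Bun_P,\Lambda)$.
\end{prop}

\begin{proof}
By \eqref{cohX} and the K\"unneth formula, the class is $f\bo+\zeta\otimes\eta$ with $f$
locally constant. The fibres of $q_P$ are connected, so we may compute $f$ at a geometric
point given by an $M$-bundle $\cE$. Decompose
$\ad\cE_2=\bigoplus_k\mathcal G_k$ according to the weights of $\lambda$. Then
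$\ad\cE_1=\bigoplus_k\mathcal G_k(ky)$. With $r_k$ the rank of $\mathcal G_k$, we get
\[
\ch_2(\ad\cE_1)-\ch_2(\ad\cE_2)
=\sum_k\Bigl(k\,c_1(\mathcal G_k)+\tfrac12k^2r_k\,c_1(\cO(y))\Bigr)\cdot\tau .
\]
This identity is valid with supports. Indeed it is pulled back from the cohomology of
$\prod_kB\mathrm{GL}_{r_k}\times B\mathbb G_m$ relative to $\prod_kB\mathrm{GL}_{r_k}$, which
injects into the absolute cohomology.

Now $\bigotimes_k(\det\mathcal G_k)^{k}=\varpi(\cE)$ has degree $-d$, so the first terms add
up to $-d\,\bo$. The other terms restrict on $\Delta$ to a multiple of $\bo$ which does not
depend on $\cE$.
\end{proof}

\subsection{Commutation of two legs}

In the rest of this section all representations of $\LL G$ are trivial on the centre of
$\widehat G$. Their Hecke operators preserve the connected component of $\Bun_G$ containing
the trivial bundle. Since $\Wh_G$ only sees that component, we work on it.

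Let $V,V'$ be two such representations, with legs $y,x$, and let
$\Omega\in\End_{\LL G}(V'\otimes V)$. For $S=S_{V'\boxtimes V}$, let $\gamma(\Omega)$ be the
composite
\[
S\longrightarrow S\otimes\Delta_*\Lambda\xrightarrow{\ \Omega\ }S\otimes\Delta_*\Lambda
\xrightarrow{\ \tau\ }S(1)[2],
\]
where $\Delta$ is now the diagonal $x=y$. We use the same notation for the induced
transformation of $T_{V'\boxtimes V}$.

\begin{prop}\label{commutator}
There is $\Omega\in\End_{\LL G}(V'\otimes V)$ such that, under the isomorphisms
$T_{V'}T_V\simeq T_{V'\boxtimes V}\simeq T_VT_{V'}$,
\[
T_{V'}(c_V)-c_V\,T_{V'}=\gamma(\Omega).
\]
\end{prop}

\begin{proof}
Both terms on the left come from morphisms $S\to S(1)[2]$ on the Hecke stack with two legs.
They are the direct images of cup product with $c$ on the two convolution stacks. Off the
diagonal both convolution maps are isomorphisms. The two classes agree there, since $c$ is
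insensitive to a simultaneous modification at $x\neq y$. So the difference factors through
$i_*i^!S(1)[2]$, where $i$ is the inclusion of the locus $x=y$.

As $S$ is universally locally acyclic over $\Bun_G\times X^2$, the class $\tau$ gives an
isomorphism $i^*S\simeq i^!S(1)[2]$ \cite[IV.2]{FS}. The difference is therefore of the form
$\gamma(\Omega)$, where $\Omega$ is an endomorphism of $i^*S=S_{V'\otimes V}$ on $\Hck_G$.

By duality for convolution, such an endomorphism is a map $S_{V''}\to S_\Lambda$ with
$V''=\End(V'\otimes V)$. The restriction of $S_{V''}$ to the unit section $\Bun_G\times X$ lies
in degrees $\leq0$. Its $H^0$ is the local system $(V'')^{\widehat G}$, pulled back from $X$.
Our component of $\Bun_G$ is connected, so $\Omega$ is an element of $(V'')^{\LL G}$.
\end{proof}

We shall not need to know $\Omega$.

\subsection{Value on Whittaker coefficients}

\begin{prop}\label{cwhit}
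For each $V$ there is $z_V\in\End_{\LL G}(V)$ with the following property. For every $I$ and
every $C\in D(\Bun_G\times X^I\times X)$, the transformation $c_V$ acts on $\Wh_GT_V(C)$ by
$z_V\,\bo$.
\end{prop}

\begin{proof}
Call $V$ good if it has this property. Direct sums and direct summands of good
representations are good. Representations of $\Gamma$ are good, because $c$ vanishes on the
unit section.

Let $V$ and $V'$ be good, and consider $\Wh_GT_{V'}T_V$ with two legs. The class of the outer
modification acts by $z_{V'}\bo$. By Proposition \ref{commutator}, the class of the inner one
acts by $z_V\bo+\gamma(\Omega)$. Restrict to the diagonal. The sum of the two classes becomes
$c_{V'\otimes V}$ by additivity. The map $\gamma(\Omega)$ becomes the product of $\Omega$ and
$\Delta^*\tau\in H^2(X,\Lambda(1))=\Lambda\bo$. So $V'\otimes V$ is good.

Fix a Borel subgroup $B=TU$ and a simple factor of $\widehat G_{\mathrm{ad}}$. Let $\theta$ be
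its dominant short root, all roots being called short in the simply laced case. Extend the
representation of highest weight $\theta$ to the stabilizer of $\theta$ in $\LL G$, and let $V$
be the induced representation of $\LL G$. These representations, together with those of
$\Gamma$, form a faithful family for $\widehat G_{\mathrm{ad}}\rtimes\Gamma$. So they generate
all its representations, and it suffices to show that $V$ is good.

Let $Y=\Hck_G\times_{h_2,\Bun_G}\Bun_U$. By the projection formula, $\Wh_GT_V(C)$ is obtained by
integrating $C\otimes h_{1!}(S_V\otimes\psi^{-1})$ over $\Bun_G$, where
$h_1\colon Y\to\Bun_G\times X$. Stratify $Y$ by semi-infinite orbits. By Proposition \ref{cs}
below, only one stratum contributes to $h_{1!}(S_V\otimes\psi^{-1})$. It is the one where
$\cE_1$ is in position $LU\,\theta'(\xi)$ relative to $\cE_2$, for $\theta'$ a Galois conjugate of
$\theta$. The excision maps commute with cup products. So the action of $c$ only depends on its
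restriction to the intersection of this stratum with the support of $S_V$.

That intersection is the orbit of $L^+U$. It is thus the quotient by $\underline{U(F)}$ of an
iterated affine bundle over a connected finite \'etale cover $X'$ of $X$. As $U(F)$ is an
increasing union of pro-$p$ groups, it has the cohomology of $X'$. Finally
$H^2(X',\Lambda(1))$ is spanned by $\bo$. Hence $c$ acts by a multiple of $\bo$.
\end{proof}

\section{Comparison of Whittaker coefficients}

In this section we prove the main theorem. We define a comparison map and study its cone by
means of two morphisms on $\Par_P$. The first kills classes on the spectral side, and the second
kills classes on the geometric side.

\subsection{The comparison map}

For $\cF\in\QCoh(\Par_P)$ and $A\in D(\Bun_M)$, put
\[
\Psi(\cF,A)=\Wh_M(\sfq_*\cF*A),\qquad\Phi(\cF,A)=\Wh_G\Eis_{\cF}(A).
\]
Lemma \ref{rodier} and the counit $\sfq^*\sfq_*\to\id$ give a natural map
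\[
\alpha\colon\Psi(\cF,A)\xrightarrow{\ r\ }\Phi(\cO,\sfq_*\cF*A)
=\Phi(\sfq^*\sfq_*\cF,A)\longrightarrow\Phi(\cF,A).
\]
Let $Z(\cF,A)$ be its cone. The functors $\Psi$ and $\Phi$ and the map $\alpha$ are balanced over
$\QCoh(\Par_M)$, by the projection formula and Theorem \ref{enhanced}. In particular
\begin{equation}\label{balanced}
Z(\sfq^*\cM,A)\simeq Z(\cO,\cM*A),\qquad\Phi(\sfq^*\cM,A)\simeq\Phi(\cO,\cM*A).
\end{equation}
By Lemmas \ref{weights} and \ref{rodier},
\begin{equation}\label{base}
Z(\cO,A)=0\quad\text{if $A$ has height $\leq0$.}
\end{equation}

From now on $V$ is the irreducible representation of $\widehat G$ of highest weight $\lambda$. We
extend it to $\LL G$ so that its highest weight line is $L$. It is trivial on the centre of
$\widehat G$. Put $E=V\otimes L^{-1}$. This representation of $\LL H$ has heights $\leq0$. Its
part of height $0$ is a line, given by an $\LL P$-linear map $u\colon\Lambda\to E$.

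On $\Par_P$ we set
\[
\cB_0=\textstyle\int\cO=\cO\oplus\cO[1],\qquad\cB=\int E,\qquad
\overline{\cB}=\mathrm{cone}(\cO[1]\to\cB_0\to\cB).
\]
Let $t\colon\cO\to\cB$ and $\bar t\colon\cO\to\overline{\cB}$ be induced by $u$ on the summand
$\cO$ of $\cB_0$. Call a map in $\QCoh(\Par_P)$ \emph{leading} if its cone has a finite filtration
by objects $\sfq^*\cM$ with $\cM$ of negative height. The maps $\cB_0\to\cB$ and $\bar t$ are
leading. Tensor products of leading maps between objects filtered in heights $\leq0$ are leading.

\subsection{A Koszul complex}

\begin{lemm}\label{koszul}
Let $A$ have height $d\neq0$. Every cohomology class of $\Psi(\cO,A)$ is killed by
$t^{\otimes n}\colon\cO\to\cB^{\otimes n}$ for $n$ large.
\end{lemm}

\begin{proof}
Let $E'=(\widehat{\mathfrak g}\cdot L)\otimes L^{-1}$. It is an $\LL P$-submodule of $E$ containing
the image of $u$. The Killing form identifies its dual with
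$\Lambda h\oplus\widehat{\mathfrak n}$, where $h$ is dual to $\lambda$. The element $h$ is fixed by
$\LL M$ and has no zero eigenvalue on $\widehat{\mathfrak n}$. So the fibre of
$u^*\colon E'^*\to\Lambda$ over $1$ is $h+\widehat{\mathfrak n}\simeq\LL P/\LL M$.

Thus $B\LL M\to B\LL P$ is affine, with algebra $\Sym(E')\otimes_{\Sym(\Lambda)}\Lambda$. Let
$\sfs\colon\Par_M\to\Par_P$ be the induced map. By \S\ref{par},
\[
\sfs_*\cO=\Sym\bigl(\textstyle\int E'\bigr)\otimes_{\Sym(\cB_0)}\cO .
\]
Here $\Sym(\cB_0)=\cO[t,\varepsilon]$, with $\varepsilon$ in degree $-1$, and it maps to $\cO$ by
$t\mapsto1$ and $\varepsilon\mapsto0$.

Put $\mathcal Q=\Sym(\int E')/(t-1)$. This is the colimit of the $\Sym^n(\int E')$ along
multiplication by $t$. Tensoring $\mathcal Q$ with the triangle
$\cO[1]\to\cO[\varepsilon]\to\cO$ of $\cO[\varepsilon]$-modules gives a triangle
\[
\sfs_*\cO[1]\to\mathcal Q\to\sfs_*\cO .
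\]
Since $\sfq\sfs=\id$, the sheaf $\sfq_*\mathcal Q$ has height $0$. So $\sfq_*\mathcal Q*A$ has height
$d\neq0$, and $\Psi(\mathcal Q,A)=0$.

As $\Psi$ commutes with colimits, each class is killed by some
$t^n\colon\cO\to\Sym^n(\int E')$. In characteristic zero the symmetric map $t^{\otimes n}$ factors
through $t^n$.
\end{proof}

\subsection{Euler's identity}

\begin{prop}\label{euler}
For every $n$ there is a map
$e\colon\cB^{\otimes n}\to\cB^{\otimes n}\otimes\overline{\cB}$ in $\QCoh(\Par_P)$ such that:
\begin{enumerate}
\item for all $d$ and all $A$ of height $d$, we have
$\Phi(e,A)=d\cdot\Phi(\id\otimes\bar t,A)$;
\item the composite of $\cB_0^{\otimes n}\to\cB^{\otimes n}$ with $e$ is zero.
\end{enumerate}
\end{prop}

\begin{proof}
Let $I=\{1,\dots,n\}$. We use the legs $x_1,\dots,x_n$ and an extra leg $y$, and we let
$\pr\colon X^I\times X\to X^I$ forget $y$. For $A$ of height $d$, put
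$A'=T_{(L^{-1})^{\boxtimes I}}A$, which has height $d-n\langle\varpi,\lambda\rangle$. Set
\[
\cY=\Wh_G\,T_{V^{\boxtimes I}}\Eis_P(A'),\qquad
\cT=\Wh_G\,T_{V^{\boxtimes I}}\,T_{V,y}\,\Eis_P(T_{L^{-1},y}A').
\]
These are lisse sheaves on $X^I$ and $X^I\times X$. By Theorem \ref{enhanced}, their underlying
equivariant complexes are $\Phi(E^{\boxtimes n},A)$ and $\Phi(E^{\boxtimes(n+1)},A)$. The map $u$,
placed at $y$, gives $u\colon\pr^*\cY\to\cT$. Let $c\colon\cT\to\cT(1)[2]$ be induced by $c_V$ on the
factor $T_{V,y}$, in the position displayed. We compute $c\circ u$ in two ways.

\smallskip
\emph{First computation.} Move $T_{V,y}$ past the $n$ other Hecke operators by Proposition
\ref{commutator}, and then apply Proposition \ref{cwhit}. As $V$ is irreducible, $z_V$ is a scalar
$z$. With $\gamma_i(\Omega)$ attached to the diagonal $y=x_i$, we find
\[
c\circ u=\Bigl(z\,\bo+\sum_{i=1}^n\gamma_i(\Omega)\Bigr)\circ u .
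\]

\emph{Second computation.} The map $u$ comes from a nonzero map of kernels $L\delta\to S_V$ with one
leg. By Lemma \ref{plucker}(2) applied to $L\boxtimes V^*$, such maps form a line. Now the orbit
$L^+N\lambda(\xi)$ is open in the smooth Schubert cell of $\lambda$, and the restriction of $S_V$ to
it is $J_L$. Extension by zero gives a map $J_L\star\delta\to S_V$. It is nonzero in $\cK_{\{y\}}$,
because under $\gr$ it becomes the inclusion of the highest weight space. So it agrees with the map
defining $u$, up to a scalar.

This map commutes with cup products. Therefore Proposition \ref{ceis} gives
\[
c\circ u=u\circ\bigl((d+b_n)\,\bo+\zeta\otimes\eta\bigr),\qquad
b_n=b-n\langle\varpi,\lambda\rangle,
\]
for some map $\zeta\colon\cY\to\cY[1]$.

\smallskip
\emph{Integration.} We equate the two expressions. A map
$\pr^*\cY\to\cT(1)[2]=\cT\otimes\omega_X$ corresponds by adjunction to a map $\cY\to\pr_\sharp\cT$.
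Consider
\[
\pr_\sharp(u)\colon\pr_\sharp\pr^*\cY=\cY\oplus\cY[1]\longrightarrow\pr_\sharp\cT .
\]
The map $u\circ\bo=\bo\circ u$ corresponds to the restriction of $\pr_\sharp(u)$ to $\cY$. The map
$u\circ(\zeta\otimes\eta)$ corresponds to a map which factors through the summand $\cY[1]$. Let $s_i$
be the section $y=x_i$. By \eqref{gysin}, $\gamma_i(\Omega)\circ u$ corresponds to
\[
\cY\xrightarrow{\ \Omega\circ s_i^*u\ }s_i^*\cT\xrightarrow{\ s_i^*(\mathrm{unit})\ }\pr_\sharp\cT .
\]

All these maps involve only lisse objects, and they come from $\Par_P$. Precisely, define
\[
e_i\colon\cB^{\otimes n}=\int_{W^n}E^{\boxtimes n}\longrightarrow\int_{W^n}s_i^*E^{\boxtimes(n+1)}
\longrightarrow\int_{W^{n+1}}E^{\boxtimes(n+1)}\longrightarrow\cB^{\otimes n}\otimes\overline{\cB}.
\]
The first arrow is $\Omega\circ(\id\otimes u)\colon E\to E\otimes E$ in the $i$-th factor. The second is
corestriction along $s_i\colon W^n\to W^{n+1}$. The third is the projection.

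Take the $W^n$-homology of our equality and compose with the projection to $\overline{\cB}$. This kills
the term containing $\zeta$. By Theorem \ref{enhanced}, what remains is
\[
(d+b_n)\,\Phi(\id\otimes\bar t,A)=z\,\Phi(\id\otimes\bar t,A)+\sum_i\Phi(e_i,A).
\]
So the map $e=\sum_ie_i+(z-b_n)(\id\otimes\bar t)$, which depends neither on $d$ nor on $A$,
satisfies (1).

\smallskip
\emph{Leading term.} The endomorphism $\Omega$ acts by a scalar on the line
$L\otimes L\subset V\otimes V$. The map $\cB_0\to\overline{\cB}$ is the augmentation followed by $\bar t$.
Moreover $\pr\circ s_i=\id$. It follows that on $\cB_0^{\otimes n}$ each $e_i$ is a scalar multiple of
$\id\otimes\bar t$. Hence so is $e$; call the scalar $a$.

Choose $A$ of height $0$ with $\Wh_M(A)\neq0$, for instance an unramified principal series. By
\eqref{balanced} and Lemma \ref{rodier}, $\Phi(-,A)$ sends leading maps to isomorphisms, and
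$\Phi(\cB_0^{\otimes n},A)\neq0$. Applying (1) with $d=0$ gives $a=0$. This proves (2).
\end{proof}

\subsection{Proof of the main theorem}

\begin{theo}\label{main}
Let $G$ be a quasi-split connected reductive group over $F$, with a Whittaker datum, and let $P$ be a
parabolic subgroup with Levi factor $M$. There is an isomorphism of functors
$D(\Bun_M)\to\QCoh(\Par_G)$
\[
\Eis_P^{\spec}\circ\,\bc_M\xrightarrow{\ \sim\ }\bc_G\circ\Eis_P .
\]
\end{theo}

\begin{proof}
We first show, by induction on $d$, that $Z(\cO,A)=0$ for all $A$ of height $d$. For $d\leq0$ this is
\eqref{base}. Let $d>0$. By \eqref{balanced} and the induction hypothesis, $Z(-,A)$ sends leading maps to
isomorphisms. For every $n$ we deduce three facts.
\begin{enumerate}
\item[(a)] $Z(t^{\otimes n},A)$ is injective on cohomology. Indeed $t^{\otimes n}$ is the split injection
$\cO\to\cB_0^{\otimes n}$ followed by a leading map.
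\item[(b)] $Z(\id\otimes\bar t,A)$ is an isomorphism.
\item[(c)] $Z(e,A)=0$, by Proposition \ref{euler}(2).
\end{enumerate}

Let $v$ be a cohomology class of $Z(\cO,A)$, and let $v_n$ be its image in $Z(\cB^{\otimes n},A)$. By Lemma
\ref{koszul} we can choose $n$ so that $t^{\otimes n}$ kills the boundary of $v$ in $\Psi(\cO,A)[1]$. Then
$v_n$ is the image of a class of $\Phi(\cB^{\otimes n},A)$.

Put $g=d\,(\id\otimes\bar t)-e$. By Proposition \ref{euler}(1) we have $\Phi(g,A)=0$. Hence $Z(g,A)$ kills
$v_n$. But $Z(g,A)$ is an isomorphism by (b) and (c), since $d\neq0$ in $\Lambda$. So $v_n=0$, and $v=0$ by
(a). This completes the induction.

Thus $Z(\cO,A)=0$ for every $A$. The category $\QCoh(\Par_G)$ is generated by bundles attached to
representations of $\widehat G$. Their pullbacks to $\Par_P$ have finite filtrations by objects
$\sfq^*\cM$. So \eqref{balanced} gives $Z(\sfp^*\cV,A)=0$ for all $\cV$.

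Let $\cV$ be perfect. The projection formula and $\alpha$ now give isomorphisms, natural in $\cV$ and $A$,
\begin{align*}
R\Gamma(\Par_G,\cV\otimes\sfp_*\sfq^*\bc_M(A))
&=R\Gamma(\Par_M,\sfq_*\sfp^*\cV\otimes\bc_M(A))=\Psi(\sfp^*\cV,A)\\
&\xrightarrow{\ \sim\ }\Phi(\sfp^*\cV,A)=\Wh_G(\cV*\Eis_P(A))\\
&=R\Gamma(\Par_G,\cV\otimes\bc_G\Eis_P(A)).
\end{align*}
Since $\QCoh(\Par_G)$ is compactly generated by perfect complexes, Yoneda's lemma concludes the proof.
\end{proof}

\section{The categorical correspondence for classical groups}

We now draw the consequences of Theorem \ref{main}, first for arbitrary groups and then for classical
groups. We return to the full stacks of parameters. Representations are regarded as sheaves extended by
zero from the trivial bundle.

\subsection{Induced representations}

\begin{coro}\label{springer}
For every smooth representation $\pi$ of $M(F)$,
\[
\bc_G\bigl(\Ind_{P(F)}^{G(F)}\pi\bigr)\simeq\sfp_*\sfq^*\bc_M(\pi),
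\]
the induction being normalized. Suppose that $G$ is split, and let $\mathcal I$ be an Iwahori subgroup. Let
$\Par_B^{u}\subset\Par_B$ be the preimage of the unramified component of $\Par_T$. Then
$\bc_G(\cInd_{\mathcal I}^{G(F)}\Lambda)$ is the coherent Springer sheaf $\sfp_*\cO_{\Par_B^u}$ of
\cite{BCHN,Zhu}.
\end{coro}

\begin{proof}
Since $H^1(\cO)=0$ on the curve, the preimage in $\Bun_P$ of the stratum of trivial $M$-bundles is
$B\underline{P(F)}$. So $\Eis_P(\pi)$ is the induced representation, and Theorem \ref{main} applies.

The representation $\cInd_{\mathcal I}^{G(F)}\Lambda$ is induced from the universal unramified character of
$T(F)$. By the correspondence for tori \cite{Zou}, $\bc_T$ sends this character to the structure sheaf of
the unramified component.
\end{proof}

\subsection{The equivalence}

The categorical conjecture \cite[X.1.4]{FS} predicts an equivalence $D(\Bun_G)\simeq\IndCoh(\Par_G)$ which is
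compatible with the spectral action and sends $\cInd_{U(F)}^{G(F)}\psi$ to the structure sheaf. We use the
following result, in the form recalled in the introduction of \cite{HSX}.

\begin{theo}[Hansen--Mann, {\cite[Theorem 8.3.7]{HM}}]\label{hm}
Let $G$ be a very well-understood quasi-split group. Assume that:
\begin{enumerate}
\item \cite[Conjecture 8.2.1]{HM} holds for the generic Bernstein blocks of $G$ and of its Levi subgroups;
\item for every discrete parameter of these groups, the number of supercuspidal representations in its packet
equals the number of cuspidal coherent sheaves attached to it;
\item the enhanced Whittaker coefficient is compatible with Eisenstein series
\cite[Conjecture 5.4.1]{HM}, for $G$ and for its Levi subgroups.
\end{enumerate}
Then the categorical conjecture holds for $G$.
\end{theo}

\begin{theo}\label{cllc}
Let $G$ be a quasi-split unitary, symplectic, special orthogonal or general spin group which is very
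well-understood. Then the categorical conjecture holds for $G$ with coefficients in
$\overline{\mathbb Q}_\ell$.
\end{theo}

\begin{proof}
We check the hypotheses of Theorem \ref{hm}. The first is the main theorem of \cite{HSX}.

For the second, the simple cuspidal sheaves attached to a discrete parameter correspond to its cuspidal
enhancements, by \cite{BMK}. For the groups considered, so do the supercuspidal members of its packet. This is
due to M\oe glin and Moussaoui for split symplectic and orthogonal groups \cite{Mou}. We refer to the
introduction and the appendix of \cite{HSX} for the other cases.

The third hypothesis is Theorem \ref{main} for $G$ and its Levi subgroups, in view of Remark \ref{adjoint}.
\end{proof}

\appendix

\section{Whittaker vanishing for quasi-minuscule representations}

We keep the notations $B=TU$, $\theta$, $V$ and $Y$ from the end of the proof of Proposition \ref{cwhit}. For a
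cocharacter $\nu$, let $\Sigma_\nu=LU\,\nu(\xi)\subset\Gr_G$ be the semi-infinite orbit. On each stratum of $Y$,
the $U$-structure of $\cE_2$ induces a $B$-structure on $\cE_1$. Relative to it, $\cE_2$ lies in $\Sigma_\nu$,
where $\nu$ runs through a fixed Galois orbit. We denote this stratum by $Y_\nu$. On it, $\cE_1$ lies in
$\Sigma_{-\nu}$ relative to $\cE_2$.

\begin{prop}\label{cs}
If $\nu$ is not a Galois conjugate of $-\theta$, then
$h_{1!}\bigl((S_V\otimes\psi^{-1})|_{Y_\nu}\bigr)=0$.
\end{prop}

\begin{proof}
On $Y_\nu$, the map $h_1$ factors through the stack classifying the leg $y$, the cocharacter $\nu$, the $B$-bundle
$\cE_1$, and a trivialization of the modified $T$-bundle $\cE_{1,T}(-\nu y)$. The geometric fibres over this stack
are the orbits $\Sigma_\nu$. So we must show that
\[
R\Gamma_c(\Sigma_\nu,S_V\otimes\cL)=0,
\]
where $\cL$ is the pullback of $\psi^{-1}$. At a geometric point $G$ splits over $\BdR^+$. We may therefore replace
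$V$ by the irreducible representation of $\widehat G$ of highest weight $\theta$. Its weights are $0$ and the short
coroots of one simple factor. We may assume that $\nu$ is one of them.

\smallskip
\emph{The sheaf $\cL$.} We have $U/[U,U]=\prod\mathrm{Res}_{F_\alpha/F}\mathbb G_a$, the product running over the
Galois orbits of simple roots. For a point $u\,\nu(\xi)$ and a simple root $\alpha$, let
$\mathrm{res}_\alpha\in\BdR/\BdR^+$ be the $\alpha$-coordinate of $\nu(\xi)^{-1}u\,\nu(\xi)$. Up to a constant line,
\[
\cL=\bigotimes_\alpha\mathrm{res}_\alpha^*\cL_\alpha .
\]
Here $\cL_\alpha$ is the multiplicative local system defined by the $F_\alpha$-torsor of the fundamental exact
sequence and by a character of $F_\alpha$. This character is nontrivial, because $\psi$ is generic.

Over $\mathbb A^1=\xi^{-1}\BdR^+/\BdR^+$, the total space of the torsor is the Banach--Colmez space of $\cO(1)$, a
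perfectoid open disc. Its cohomology with compact supports is a line, on which translations act trivially. Hence
\begin{equation}\label{line}
R\Gamma_c(\mathbb A^1,\cL_\alpha)=0 .
\end{equation}

\emph{The case $\nu\neq0$.} As $\nu\neq-\theta$, there is a simple root $\alpha$ with
$k=\langle\alpha,\nu\rangle\geq1$. The subgroup $x_\alpha(\xi^{k-1}\BdR^+)$ of $L^+U$ preserves $S_V$. It translates
$\mathrm{res}_\alpha$ through $\mathbb A^1$ and fixes the other coordinates. So $S_V\otimes\cL$ is equivariant under a
finite-dimensional quotient of this group, against the pullback of $\cL_\alpha$.

Writing $C$ for its cohomology with compact supports, we get $C\otimes\Lambda\simeq C\otimes\cL_\alpha$ on that
quotient. Applying $R\Gamma_c$ and \eqref{line} gives $C=0$.

\smallskip
\emph{The case $\nu=0$.} Let $\Sigma$ be the intersection of $\Sigma_0$ with the Schubert variety of $\theta$. Let
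$\Pi$ be the set of simple roots whose coroots are weights of $V$.

For a standard Levi subgroup $M'$, the projection $\Sigma_0\to\Gr_{M'}$ is a limit under a one-parameter subgroup.
So it maps $\Sigma$ into the union of the unit point and the Schubert varieties of $M'$ attached to those of its
coroots which are weights of $V$. Take $M'$ of semisimple rank one. This shows that on $\Sigma$ we have
$\mathrm{res}_\alpha=0$ for $\alpha\notin\Pi$, and $\mathrm{res}_\alpha\in\mathbb A^1$ for $\alpha\in\Pi$.

We claim that at most one of these coordinates is nonzero. Two elements of $\Pi$ span a subsystem of type
$A_1\times A_1$ or $A_2$. In the first case the claim follows because each coroot lies in one factor. In the second,
the projection is a unipotent $3\times3$ matrix with superdiagonal entries $a_1,a_2$ and corner entry $a_3$. This
matrix and its inverse have at most simple poles. The inverse has corner entry $a_1a_2-a_3$, so $a_1$ or $a_2$ is
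regular.

Thus $\mathrm{res}=(\mathrm{res}_\alpha)_{\alpha\in\Pi}$ maps $\Sigma$ to the union of the coordinate axes
$\mathbb A^1_\alpha$. Put $\cF=\mathrm{res}_!(S_V|_\Sigma)$. On the Levi subgroup dual to that of $\alpha\in\Pi$, the
representation $V$ has exactly one summand with weights $\alpha^\vee,0,-\alpha^\vee$. By \eqref{ct} for this Levi
subgroup and for $T$, we have:
\begin{itemize}
\item $\cF\simeq\Lambda[2]$ on each punctured axis;
\item the cohomology with compact supports of $\cF$ is the zero weight space $V_0$, placed in degree $0$;
\item the group $H^2_c(\mathbb G_m,\Lambda)$ of the punctured $\alpha$-axis maps onto the zero weight line of the
summand just mentioned.
\end{itemize}
These lines span $V_0$, because $V$ is generated from its highest weight by the simple lowering operators. They form
a basis, because $\dim V_0=|\Pi|$.

The excision sequence now shows that the stalk $\cF_0$ at the origin is concentrated in degree $-2$, and that the
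boundary map
\[
H^{-2}(\cF_0)\longrightarrow\bigoplus_{\alpha\in\Pi}H^1_c(\mathbb G_m,\Lambda)
\]
is bijective. On an affine line, an extension of the constant sheaf of $\mathbb G_m$ by a given stalk at the origin is
determined by this boundary map. Hence $\cF\simeq\bigoplus_{\alpha\in\Pi}\Lambda_{\mathbb A^1_\alpha}[2]$. By
\eqref{line},
\[
R\Gamma_c(\Sigma,S_V\otimes\cL)=\bigoplus_{\alpha\in\Pi}R\Gamma_c(\mathbb A^1,\cL_\alpha)[2]=0.\qedhere
\]
\end{proof}

\begin{thebibliography}{BCHN}

\bibitem[AB]{AB} S. Arkhipov and R. Bezrukavnikov, \emph{Perverse sheaves on affine flags and Langlands dual group},
Israel J. Math. 170 (2009).

\bibitem[AMS]{AMS} A.-M. Aubert, A. Moussaoui and M. Solleveld, \emph{Generalizations of the Springer correspondence
and cuspidal Langlands parameters}, Manuscripta Math. 157 (2018).

\bibitem[BCHN]{BCHN} D. Ben-Zvi, H. Chen, D. Helm and D. Nadler, \emph{Coherent Springer theory and the categorical
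Deligne--Langlands correspondence}, Invent. Math. 235 (2024).

\bibitem[Ber]{Ber} D. Beraldo, \emph{Sheaves of categories with local actions of Hochschild cochains}, Compos. Math.
155 (2019).

\bibitem[BMK]{BMK} A. Bertoloni Meli and T. Koshikawa, \emph{Cuspidal sheaves on the stack of $L$-parameters},
arXiv:2611.00220.

\bibitem[BF]{BF} R. Bezrukavnikov and M. Finkelberg, \emph{Equivariant Satake category and Kostant--Whittaker
reduction}, Mosc. Math. J. 8 (2008).

\bibitem[BG]{BG} A. Braverman and D. Gaitsgory, \emph{Deformations of local systems and Eisenstein series}, Geom.
Funct. Anal. 17 (2008).

\bibitem[CS]{CS} W. Casselman and J. Shalika, \emph{The unramified principal series of $p$-adic groups II},
Compositio Math. 41 (1980).

\bibitem[FS]{FS} L. Fargues and P. Scholze, \emph{Geometrization of the local Langlands correspondence},
arXiv:2102.13459.

\bibitem[FGV]{FGV} E. Frenkel, D. Gaitsgory and K. Vilonen, \emph{Whittaker patterns in the geometry of moduli spaces
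of bundles on curves}, Ann. of Math. 153 (2001).

\bibitem[Gai]{Gai} D. Gaitsgory, \emph{The semi-infinite intersection cohomology sheaf}, Adv. Math. 327 (2018).

\bibitem[Gin]{Gin} V. Ginzburg, \emph{Perverse sheaves on a loop group and Langlands' duality},
arXiv:alg-geom/9511007.

\bibitem[GLC]{GLC} J. Campbell, L. Chen, D. Gaitsgory, S. Raskin et al., \emph{Proof of the geometric Langlands
conjecture III: compatibility with parabolic induction}, preprint, 2024.

\bibitem[Hai]{Hai} T. Haines, \emph{The stable Bernstein center and test functions for Shimura varieties}, in
Automorphic forms and Galois representations, Vol.~2, Cambridge Univ. Press, 2014.

\bibitem[Ham]{Ham} L. Hamann, \emph{Geometric Eisenstein series, intertwining operators, and Shin's averaging
formula}, arXiv:2209.08175.

\bibitem[HHS]{HHS} L. Hamann, D. Hansen and P. Scholze, \emph{Geometric Eisenstein series I: finiteness theorems},
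arXiv:2409.07363.

\bibitem[HI]{HI} L. Hamann and N. Imai, \emph{Dualizing complexes on the moduli of parabolic bundles},
arXiv:2401.06342.

\bibitem[Han]{Han} D. Hansen, \emph{Beijing notes on the categorical local Langlands conjecture}, arXiv:2310.04533.

\bibitem[HM]{HM} D. Hansen and L. Mann, \emph{The categorical local Langlands conjecture}, preprint, 2026.

\bibitem[HSX]{HSX} D. Helm, M. Solleveld and Y. Xu, \emph{A generic categorical local Langlands correspondence for
quasi-split reductive groups}, arXiv:2606.10149.

\bibitem[LW]{LW} S. Liu and Z. Wang, \emph{Higher period integrals and derivatives of $L$-functions}, preprint, 2025.

\bibitem[Lur]{Lur} J. Lurie, \emph{Higher Algebra}, 2017.

\bibitem[Mou]{Mou} A. Moussaoui, \emph{Centre de Bernstein dual pour les groupes classiques}, Represent. Theory 21
(2017).

\bibitem[NP]{NP} B. C. Ng\^o and P. Polo, \emph{R\'esolutions de Demazure affines et formule de Casselman--Shalika
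g\'eom\'etrique}, J. Algebraic Geom. 10 (2001).

\bibitem[Ras]{Ras} S. Raskin, \emph{Chiral principal series categories I: finite dimensional calculations}, Adv.
Math. 388 (2021).

\bibitem[Rob]{Rob} M. Robalo, \emph{$K$-theory and the bridge from motives to noncommutative motives}, Adv. Math. 269
(2015).

\bibitem[Rod]{Rod} F. Rodier, \emph{Whittaker models for admissible representations of reductive $p$-adic split
groups}, Proc. Sympos. Pure Math. 26 (1973).

\bibitem[Sch]{Sch} P. Scholze, \emph{Geometrization of the local Langlands correspondence, motivically},
arXiv:2501.07944.

\bibitem[Vog]{Vog} D. Vogan, \emph{The local Langlands conjecture}, Contemp. Math. 145 (1993).

\bibitem[Zhu]{Zhu} X. Zhu, \emph{Coherent sheaves on the stack of Langlands parameters}, arXiv:2008.02998.

\bibitem[Zou]{Zou} K. Zou, \emph{The categorical form of Fargues' conjecture for tori}, arXiv:2202.13238.

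\end{thebibliography}

\end{document}
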